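# Discreteness of area and energy spectra in real-analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the areas of closed pseudoholomorphic curves in a compact nearly Kähler six-manifold form a closed discrete set. This follows from a general theorem: in a compact real-analytic manifold, pseudoholomorphic curves and branched minimal surfaces of bounded genus and area fall into finitely many deformation classes. The same holds for harmonic maps of bounded energy from a fixed surface. In particular, we prove the conjecture of L. Simon and F.-H. Lin that harmonic two-spheres in an analytic manifold have discrete energy spectrum.

## 1. Results

Let $M$ be a closed real-analytic manifold and $\Sigma$ a closed connected Riemann surface. We consider three classes of maps $u:\Sigma\to M$.

- **(J)** $M$ has an analytic almost complex structure $J$, and $u$ is $J$-holomorphic. The genus of $\Sigma$ is fixed and its complex structure is free.
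- **(M)** $M$ has an analytic metric, and $u$ is harmonic and weakly conformal. The genus of $\Sigma$ is fixed and its complex structure is free.
- **(H)** $M$ has an analytic metric, $u$ is harmonic, and the Riemann surface $\Sigma$ is fixed.

Two members of a class are *deformation equivalent* if, up to isomorphism of domains, they are joined by a piecewise $C^1$ path in that class. The domains stay smooth along the path.

**Theorem 1.** *In each class, the maps of energy at most $E_0$ lie in finitely many deformation classes, for every $E_0$.*

Call a subset of $[0,\infty)$ *discrete* if it meets each bounded interval in a finite set.

**Theorem 2.** *Let $M$ be a closed analytic Riemannian manifold.*

1. *The energies of harmonic maps from any fixed $\Sigma$ to $M$ form a discrete set.*
2. *The areas of closed branched minimal surfaces of any fixed genus in $M$ form a discrete set.*

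A *pseudoholomorphic cycle* is a finite sum of simple closed pseudoholomorphic curves, with positive integer multiplicities.

**Theorem 3.** *Let $(M,J,\omega)$ be a closed almost Hermitian manifold with $J$ analytic and $d\omega$ of type $(3,0)+(0,3)$. This includes every compact strictly nearly Kähler six-manifold. The areas of all pseudoholomorphic cycles, of all genera, form a discrete set. The space of cycles of area at most $E_0$ has finitely many path components.*

**Corollary 4.** *The densities of associative integral cones in $\mathbb R^7$, and hence of special Lagrangian integral cones in $\mathbb C^3$, form a discrete set. The links need not be smooth.*

### Earlier work

For $\Sigma=S^2$, Theorem 2(1) is the conjecture of Simon and Lin; see [R2]. Simon's Łojasiewicz inequality [S] excludes accumulation of energies along smoothly convergent sequences. This gives discreteness below twice the least energy $E_{\min}$ of a nonconstant harmonic sphere. Rupflin [R2] excluded accumulation at $2E_{\min}$ for three-dimensional targets whose least-energy spheres are unbranched, nondegenerate and transverse. She also treated a single bubble, attached at an unbranched point, on a constant map of positive genus [R1]. Theorem 2 allows arbitrary bubbling and degeneration, with no nondegeneracy hypothesis.

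Verbitsky [V] showed that area is constant along paths of curves when $d\omega$ has type $(3,0)+(0,3)$. He asked how genus and area are related, and which numbers occur as areas [V, Question 2.12]. Zhang [Z, Theorem 1.1] recently proved that in any compact almost Hermitian manifold there is a constant $C$ such that simple closed curves satisfy
$$\operatorname{genus}\le (C\cdot\operatorname{area}-1)^2. \tag{1}$$
We use (1) only to remove the genus bound from Theorem 3 and Corollary 4. For generic $J$ in dimension six, finiteness of simple index-zero curves of bounded area is due to Doan and Walpuski [DW].

Finiteness of the number of components is asserted for smooth $J$ in [V, Corollary 2.11]. It does not follow from compactness, and it is false in that generality. On the four-torus with coordinates $(x,y,p,q)$, take a smooth function $f(p)\ge0$ and the orthonormal coframe $dx,\ dy,\ dp,\ dq+f\,dy$. The Hermitian form $\omega=dx\wedge dy+dp\wedge(dq+f\,dy)$ is closed. Curves in the class of the $(x,y)$-torus are graphs of periodic solutions of
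$$p_x-q_y=f(p),\qquad p_y+q_x=0.$$
Integration shows that $p,q$ are constant and $f(p)=0$. The moduli space is $f^{-1}(0)\times S^1$, where $f^{-1}(0)$ can be a Cantor set.

### Method

Near a nodal curve, the gluing equations involve both the gluing parameters and their logarithms. They need not be analytic at the nodal curve. We show that they have Gevrey expansions (§6), and we prove a finiteness theorem for arbitrary systems of such equations (§§2–5). Its proof constructs one analytic arc of solutions passing extremely close to infinitely many terms of a given sequence of solutions.

Several ingredients have classical sources. The use of Phragmén–Lindelöf follows Ilyashenko's work on Dulac's problem [I]. Elimination by Weierstrass preparation follows Denef and van den Dries [DD]. Lemma 3.4 follows the usual analysis of simple extensions of valued fields, and §6 uses a boundary value problem of Shilnikov type. Related finiteness results for planar vector fields appear in [KRS] and [O]; we do not use them.

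## 2. Gevrey–Dulac maps

Put $\xi(T)=(e^{-T},Te^{-T})$, and use the maximum norm on $\mathbb C^n$. Given $A\ge1$, $\rho>0$ and $\kappa\ge0$, set $\rho_N=\rho N^{-\kappa}$ and
$$\Delta_N=\{\xi\in\mathbb C^2:|\xi|<\rho_N\},\qquad \Delta_\infty=\{T\in\mathbb C:\operatorname{Re}T>A,\ |\operatorname{Im}T|<\operatorname{Re}T\}.$$

Let $U$ be a ball about $0$ in a complex Banach space. A Banach-valued map $f(T,a)$ on $\Delta_\infty^k\times U$ is *Gevrey–Dulac* (GD) if there are a constant $C$ and holomorphic maps
$$f_{\mathbf N}\ \text{ on }\ \Delta_{N_1}\times\dots\times\Delta_{N_k}\times U,\qquad \mathbf N\in\{1,2,\dots,\infty\}^k,$$
with the following properties. They are bounded by $C$, and $f_{(\infty,\dots,\infty)}=f$. If $\mathbf N'$ is obtained from $\mathbf N$ by replacing a finite $N_i$ by $\infty$, then
$$|f_{\mathbf N'}(\dots,T_i,\dots)-f_{\mathbf N}(\dots,\xi(T_i),\dots)|\le C\big(|\xi(T_i)|/\rho_{N_i}\big)^{N_i} \tag{2}$$
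whenever $\xi(T_i)\in\Delta_{N_i}$. We call a holomorphic function *real* if it is real at real points.

**Lemma 2.1.** *Let $f$ be GD.*

(a) *As all $T_i\to\infty$, $f$ converges uniformly to a holomorphic map $f^0(a)$. After increasing $A$ and decreasing $\rho$, all the $f_{\mathbf N}$ are as close to $f^0$ as we wish.*

(b) *After shrinking domains, compositions $f(T,g(T,a))$ of GD maps are GD. Suppose $f(T,a,w)$ is GD, $f^0(0,0)=0$, and $D_wf^0(0,0)$ is invertible. Then near $(\infty,0,0)$ the zero set of $f$ is the graph of a GD map $w(T,a)$.*

(c) *Let $I\subset\{1,\dots,k\}$. The Taylor coefficient of $\prod_{i\in I}\xi_i^{\alpha_i}$ in $f_{\mathbf N}$ is independent of $(N_i)_{i\in I}$ when $|\alpha_i|<N_i<\infty$. With the other $N_i$ infinite, these "$I$-coefficients" are GD in the remaining variables, on the same domain. They are real if $f$ is.*

*Proof.* (a) By (2), the value at $\xi_i=0$ is the limit as $T_i\to\infty$. The distance from this value is $O(|\xi_i|/\rho_{N_i})$ for finite $N_i$, by the Schwarz lemma. For $N_i=\infty$ it is $O(|\xi(T_i)|/\rho)$, by (2) with $N_i=1$. Apply this to each $i$.

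(b) Perform the same operation on each $f_{\mathbf N}$. By (a) and Cauchy's estimates, the Lipschitz and contraction constants are uniform in $\mathbf N$. Hence (2) is preserved.

(c) The monomials of degree less than $N$ in $\xi(T)$ have distinct growth rates as $T\to+\infty$, and all dominate $|\xi(T)|^N$. So (2) determines their coefficients. Cauchy's estimates give the GD property. ∎

The central result is the following.

**Theorem 5.** *Let $\mathcal F$ be a countable family of real scalar GD functions on $\Delta_\infty^k\times U$, with $U\subset\mathbb C^d$. Let $Z$ be their common real zero set. Suppose $p_n=(T^n,a^n)\in Z$, with all $T_i^n\to\infty$ and $a^n\to0$. Then infinitely many $p_n$ lie in one connected component of $Z$.*

By the Noetherian property of analytic sets, $Z$ is locally defined by finitely many of its equations. It is therefore locally connected by piecewise $C^1$ arcs [BM].

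## 3. Germs on half-strips

Write $\sigma=\operatorname{Re}s$. A statement holds *eventually* if, for every $W$, it holds on some half-strip $\{|\operatorname{Im}s|<W,\ \sigma>A_W\}$. Limits and the symbols $O,o$ refer to $\sigma\to\infty$, uniformly on each strip. Let $\mathcal O$ be the integral domain of germs of eventually holomorphic functions.

We use two standard facts about a real germ $h$. They follow from the Schwarz–Pick and Borel–Carathéodory inequalities on large discs.

- If $\operatorname{Re}h>0$ eventually, then $h(\sigma+z)/h(\sigma)\to1$ for bounded $z$. In particular $\arg h\to0$.
- If $\operatorname{Re}h$ is $o(1)$, $O(1)$, $o(\sigma)$ or $O(\sigma)$, then so is $h$.

A *unit* is a germ $u$ with a finite nonzero limit and $su'\to0$. For a real germ $\ell$, write $\ell\succ0$ if
$$\ell(\sigma)\to+\infty,\qquad \int^\infty(\ell')_-\,d\sigma<\infty,\qquad \liminf\operatorname{Re}(s\ell')\ge0.$$

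A *scale* is a countable $\mathbb Q$-vector space $V$ of real germs, containing $\log s$, in which every nonzero $\ell$ satisfies $\ell'=O(1)$ and either $\ell\succ0$ or $-\ell\succ0$. Thus $V$ is totally ordered. It is *slow* if $\ell'\to0$ for all $\ell\in V$.

Let $G(V)$ be the group of germs $e^\ell u$, with $\ell\in V$ and $u$ a unit. A *$V$-field* is a field $K\subset\mathcal O$ with $K^\times\subset G(V)$. We record three properties.

**(G1)** *Each $g\in G(V)$ tends to $0$, is a unit, or tends to $\infty$. In the first two cases $sg'\to0$.*

It suffices to check that $s\ell'e^{-\ell}\to0$ for $\ell\succ0$. This is clear if $\ell\succeq2\log s$. Otherwise $\operatorname{Re}(s\ell')$ is bounded, so $s\ell'$ is bounded.

**(G2)** *If $g,h\in G(V)$ and $g/h\not\to-1$, then $g+h\in G(V)$.* This follows from (G1).

**(G3)** *If $V$ is slow and $g\in G(V)$, then $g'/g\to0$. Hence $|g|=e^{o(\sigma)}$.*

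**Lemma 3.1.** *The germs algebraic over a $V$-field $K$ form an algebraically closed $V$-field $\bar K$.*

*Proof.* The discriminant of a monic irreducible $P\in K[X]$ is eventually zero-free, so $P$ splits in $\mathcal O$. Thus $\bar K$ is an algebraic closure of $K$.

Consider the Newton polygon of $P$ with respect to $V$. An edge of length $n$ gives $g,h\in G(V)$ such that $P(gX)/h$ converges to a polynomial with $n$ nonzero roots. By Hurwitz's theorem and connectedness of half-strips, there are $n$ roots $\alpha$ of $P$ for which $\alpha/g$ has a finite nonzero limit. So every element of $\bar K^\times$ is asymptotic to an element of $G(V)$.

Let $F$ be a maximal $V$-field between $K$ and $\bar K$. Suppose $\alpha\in\bar K\setminus F$ has least degree over $F$, and let $P$ now be its minimal polynomial. Polynomials of smaller degree split over $F$. To show that $F(\alpha)$ is a $V$-field, which is a contradiction, it suffices to prove $\alpha-a\in G(V)$ for each $a\in F$.

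Among $a$ and the roots of $P'$, choose $\beta$ so that $\alpha-\beta$ has the smallest order of magnitude. Write $\alpha-\beta=gu$, where $g\in G(V)$ and $u\to u_0\ne0$. Divide $P(\beta+gX)$ by a coefficient of largest order. The resulting polynomial $\sum c_iX^i$ converges to a nonzero polynomial $P_0$, and $sc_i'\to0$ by (G1).

The root $u_0$ of $P_0$ is simple. Otherwise Hurwitz's theorem would give a root $\beta'$ of $P'$ with $\alpha-\beta'=o(g)$. Differentiating $\sum c_iu^i=0$ now gives $su'\to0$, so $\alpha-\beta\in G(V)$. Finally, $\alpha-a=(\alpha-\beta)+(\beta-a)$ lies in $G(V)$ by (G2) and the choice of $\beta$. ∎

**Lemma 3.2 (cut-offs).** *Let $k$ be a real germ with $k=O(q(\sigma))$, where $\log q$ is a Lipschitz function on $\mathbb R$. Let $W,A,\varepsilon>0$. There are a smooth nondecreasing function $\chi(\sigma)$, equal to $0$ for $\sigma\le A$ and to $1$ near $+\infty$, and a real germ $\tilde k$, such that:*

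- *$\tilde k$ is holomorphic on the whole strip $|\operatorname{Im}s|<W$, and $\tilde k-k=O(e^{-\sigma^2/2})$;*
- *$|\tilde k-\chi k|+|\tilde k'-\chi k'|\le\varepsilon q/\sigma$ on this strip for $\sigma\ge1$;*
- *$|\tilde k-\chi k|\le\varepsilon q/\sigma^2$ on $[1,\infty)$.*

*One $\chi$ can serve finitely many germs, and $\tilde k$ is then linear in $k$.*

*Proof.* Increase $A$ so that the bounds on $k$ and $k'$ apply. Take $\chi=\chi_0(\delta\log(\sigma/A))$ for a fixed cut-off $\chi_0$. Then $|\chi^{(i)}|\le C\delta\sigma^{-i}$ for $i=1,2,3$. With $s=\sigma+i\tau$, put $\psi=(\chi+i\tau\chi')k$, so that $\bar\partial\psi=\frac i2\tau\chi''k$.

Let $R$ be the convolution of $1_{|\tau|<W}\bar\partial\psi$ with the fundamental solution $e^{-s^2}/(\pi s)$. Gaussian decay gives $|R|+|\partial_\sigma R|\le C\delta q/\sigma^2$ on the strip for $\sigma\ge1$. The convolved function has compact support, so $R$ is eventually holomorphic and $O(e^{-\sigma^2/2})$. Take $\tilde k=\psi-R$ with $\delta$ small. ∎

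Fix real *sample points* $s_n\to\infty$. **All statements about samples allow passage to a subsequence.** By (G1), orders of magnitude in $G(V)$ can be compared on the samples.

**Lemma 3.3 (interpolation).** *Let $\lambda_n$ be real numbers with $|\lambda_n|\le\beta(s_n)$ for some $\beta\in V$. There are a scale $V_1\supset V$ and a real $g\in G(V_1)$ with $g(s_n)=e^{\lambda_n}$. If $|\lambda_n-\alpha(s_n)|\to\infty$ for all $\alpha\in V$, we can arrange that $\log g\in V_1$.*

*If $V$ is slow and $\lambda_n=o(s_n)$, the bound by $\beta$ is unnecessary and $V_1$ can be taken slow.*

*Proof.* First we interpolate a convergent sequence $c_n\to c$. Use
$$\psi(s)=c+\sum_j d_j\frac{2s_j}{s+s_j}\prod_{i<j}\frac{s-s_i}{s+s_i}.$$
Choose the samples successively, and choose $d_j$ so that $\psi(s_j)=c_j$. If $s_j$ is large enough, then $|d_j|\le2^{-j}$. Hence $\psi\to c$ in the right half-plane, $s\psi'\to0$, and $\int^\infty|\psi'|<\infty$. This settles the case where some $\lambda_n-\alpha(s_n)$ has a bounded subsequence.

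Otherwise we may assume $V=V^-\sqcup V^+$, where $\lambda_n-\alpha(s_n)$ tends to $+\infty$ on $V^-$ and to $-\infty$ on $V^+$. Both sets are nonempty. Enumerate them. Let $\alpha_j$ be the largest of the first $j$ elements of $V^-$, and $\beta_j$ the smallest of the first $j$ elements of $V^+$. We construct
$$\gamma_j=(1-\theta_j)\alpha_j+\theta_j\beta_j,\qquad k_j=(\gamma_j-\gamma_{j-1})',\qquad \ell_j=\int_1^s\sum_{i\le j}\tilde k_i,$$
with $\gamma_0=0$ and $\theta_j\in[0,1]$.

At step $j$, choose $A_j\ge j$ beyond the previous sample and the transition interval of $\chi_{j-1}$. Take it so large that every difference $\mu\succ0$ of the $2j$ listed elements satisfies
$$\operatorname{Re}(s\mu')\ge-1/j\quad(\sigma\ge A_j,\ |\operatorname{Im}s|<j),\qquad \int_{A_j}^\infty(\mu')_-\le2^{-j}.$$
Apply Lemma 3.2 with $(W,A,\varepsilon,q)=(j,A_j,2^{-j},1)$, using one cut-off $\chi_j$ for all $\theta_j$. The difference $\ell_j-\gamma_j$ has a finite limit. So at a distant sample, $\ell_j(s_n)<\lambda_n$ for $\theta_j=0$ and $\ell_j(s_n)>\lambda_n$ for $\theta_j=1$. Select this sample, and choose $\theta_j$ to give equality.

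The limit $\ell=\lim\ell_j$ is a real germ with $\ell(s_n)-\lambda_n\to0$. Moreover
$$\ell'=\sum_j(\chi_j-\chi_{j+1})\gamma_j'+R,$$
where $R=o(1/\sigma)$ by dominated convergence, and $|R|\le\sigma^{-2}$ on the real axis. The sum is eventually a convex combination. The choice of $A_j$ and the values at the samples therefore give $\alpha\prec\ell\prec\beta$ for all $\alpha\in V^-$ and $\beta\in V^+$. This also gives $\operatorname{Re}(s\ell')=O(\sigma)$, so $\ell'=O(1)$. Add a function $\psi$ as above to obtain $\ell(s_n)=\lambda_n$, and take $V_1=V+\mathbb Q\ell$.

In the slow case, apply this to the scale $V+\mathbb Qs$, and keep only the elements $\ell$ with $\ell(s_n)=o(s_n)$. They satisfy $\varepsilon s\pm\ell\succ0$ for all rational $\varepsilon>0$, so $\ell'\to0$. ∎

**Lemma 3.4 (adjoining a sequence).** *Let $V$ be slow, $K$ a countable $V$-field of real germs, and $y_n$ real numbers with $|y_n|\le e^{o(s_n)}$. There are a slow scale $V_1\supset V$, a real germ $y$ and $c>0$ such that $K(y)$ is a $V_1$-field and $y(s_n)-y_n=O(e^{-cs_n})$.*

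*Proof.* Replace $K$ by the real germs in $\bar K$, so that $\bar K=K+iK$. Polynomials in $y$ then factor into terms $y-a-ib$ with $a,b\in K$. By (G2), it suffices to arrange
$$y-a\in G(V_1)\cup\{0\}\quad\text{for all }a\in K. \tag{3}$$
We may assume that each sequence $y_n-a(s_n)$ is nonzero for large $n$, and that all ratios $(y_n-a(s_n))/b(s_n)$ converge in $[-\infty,\infty]$. We first choose an approximation $z$.

*Case 1: for some $a_0\in K$, the sequence $y_n-a_0(s_n)$ is not asymptotic to $b(s_n)$ for any $b\in K^\times$.* Put $z=a_0$.

*Case 2: there is no such $a_0$.* Then every approximation from $K$ can be improved. By countability there are $a_j\in K$ such that $b_j=a_{j+1}-a_j$ satisfies
$$y_n-a_j(s_n)\sim b_j(s_n),\qquad b_{j+1}=o(b_j),$$
and, for each $a\in K$, $b_j=o(a_j-a)$ when $j$ is large.

Put $z=a_1+\sum_j\tilde b_j$, using Lemma 3.2 with $W=j$ and $\varepsilon=2^{-j}$. Take weights $q_j\le q_{j-1}$ equal to $|b_j(\sigma)|$ near infinity. By (G1), we can take $A_j\ge j$ so large that
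$$|b_j/b_i|+|s(b_j/b_i)'|\le2^{-j}\qquad(i<j,\ \sigma\ge A_j,\ |\operatorname{Im}s|<j).$$
For fixed $i$,
$$\frac{z-a_i}{b_i}-1=\sum_{j\le i}\frac{\tilde b_j-b_j}{b_i}+\sum_{j>i}\frac{\tilde b_j}{b_i}.$$
Each term tends to zero, and so does $s$ times its derivative. On a fixed half-strip, both are at most $C2^{-j}$ for large $j$. Hence $(z-a_i)/b_i$ is a unit with limit $1$.

In either case put $\delta_n=y_n-z(s_n)$. If $\delta_n$ is exponentially small in $s_n$ along a subsequence, take $y=z$. Otherwise $\log|\delta_n|=o(s_n)$. Lemma 3.3 then gives a slow $V_1$ and a real $g\in G(V_1)$ with $g(s_n)=\delta_n$, and we take $y=z+g$.

In Case 1, (3) follows from (G2). In Case 2, $g=o(b_j)$ for every $j$, so $(y-a_j)/b_j$ is a unit. Then (3) follows from $y-a=(y-a_j)+(a_j-a)$ with $j$ large. ∎

**Lemma 3.5 (change of parameter).** *Let $V$ be a scale containing an element comparable to $s$, and let $\Lambda_n/s_n\to\infty$. There are samples $t_n\asymp\Lambda_n$, a real germ $\phi(t)\to+\infty$, and a slow scale $\tilde V$ in the variable $t$, such that*
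$$\phi(t_n)=s_n,\qquad \phi'\to0,\qquad t\phi'=O(\phi),\qquad G(V)\circ\phi\subset G(\tilde V).$$

*Proof.* Suppose first that $\log\Lambda_n=O(s_n)$. By Lemma 3.3 we may assume that $V$ contains $\mu$ with $e^{\mu(s_n)}\asymp\Lambda_n$. Put $t=e^{\mu(s)}$ and $h=s\mu'$. Since $\mu\succ\log s$, we have $\liminf\operatorname{Re}h\ge1$ and $t'=th/s\to\infty$.

For some fixed $\delta>0$ and all large $\sigma$, we have $|t'(\sigma+z)/t'(\sigma)-1|\le\frac12$ when $|z|\le\delta$. So the inverse $\phi$ is holomorphic on discs of radius $\delta t'(\sigma)/2\to\infty$. It satisfies $\phi'\to0$ and $t\phi'/\phi=1/h$.

Now $t\,\frac d{dt}=h^{-1}s\frac d{ds}$, so units remain units. If $\ell\succ0$ and $\varepsilon>0$, the arguments of $s\ell'+\varepsilon$ and of $h$ tend to zero. Hence $\liminf\operatorname{Re}(s\ell'/h)\ge0$, and $\ell\circ\phi\succ0$. Take $\tilde V=V\circ\phi$.

Otherwise we may assume $s_n=o(\log\Lambda_n)$. Put $t_n=\Lambda_n$. Lemma 3.3, applied to $\mathbb Q\log t$, gives $\phi$ with $\phi(t_n)=s_n$ and $0\prec\phi\prec\varepsilon\log t$ for all rational $\varepsilon>0$. Thus $t\phi'\to0$. Units remain units, and $t(\ell\circ\phi)'\to0$ for $\ell\in V$.

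If $\ell\succ0$, write $\ell=\ell_1-\ell_2$ on the real axis, with both terms nondecreasing and Lipschitz and $\ell_2$ bounded. Both $\ell_i\circ\phi$ have finite negative variation. The second is bounded, so it has finite total variation. Hence $\ell\circ\phi\succ0$. Take $\tilde V=V\circ\phi+\mathbb Q\log t$. ∎

## 4. A Weierstrass algebra

Let $V$ be slow and $K$ a countable $V$-field of real germs. Suppose we have a nonzero $\mathbb Q$-subspace $\Gamma\subset\mathbb R$ and a linear map $w\mapsto\ell_w$ from $\Gamma$ to $K$, with $\ell_w/s\to w$. By (G1), $\ell_w'\to w$. So $V'=V+\{\ell_w:w\in\Gamma\}$ is a scale. Put $E^w=e^{-\ell_w}$; then $|E^w|=e^{-(w+o(1))\sigma}$.

Let $Y=(Y_1,\dots,Y_m)$. We consider real functions $F(s,Y)$ equipped with a formal expansion $\sum_{w\in\Gamma}F_w$, where $F_w\in E^wK[Y]$. Only finitely many *weights* $w$ may occur below any bound. We add and multiply functions and expansions simultaneously.

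For $\varepsilon>0$ put $\nu=e^{\varepsilon\sigma}$. Let $|H|_\varepsilon$ be the sum of the moduli of the terms of the Taylor series of $H(s,\cdot)$, evaluated at $Y=(\nu,\dots,\nu,\nu^2)$. When all weights are nonnegative, define
$$\|F\|_\varepsilon=\sum_{w<\nu}\nu^w|F_w|_\varepsilon+\nu^\nu\Big|F-\sum_{w<\nu}F_w\Big|_\varepsilon .$$
This is a function of $s$. It is submultiplicative, because $\nu^\nu\le\nu^w$ for $w\ge\nu$.

Let $\mathcal W_m^+$ consist of the $F$ with positive weights for which there is an $\varepsilon>0$ such that, eventually, $F$ and all the $F_w$ are holomorphic on the above polydisc and $\|F\|_\varepsilon\le1$. Here $\varepsilon$ is independent of the strip, and the half-strips are independent of $w$.

Suppose all weights of $F$ are at least $w_1$, and let $0\le w_0<w_1$ and $\varepsilon\le\varepsilon_0/2$. Comparison term by term gives, eventually,
$$\|E^{-w_0}F\|_\varepsilon\le|E^{-w_0}|\,e^{-\varepsilon_0w_1\sigma/2}\,\|F\|_{\varepsilon_0}. \tag{4}$$
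In particular, each $F\in\mathcal W_m^+$ has a $\delta>0$ such that
$$\|F\|_\varepsilon\le e^{-\delta\sigma}\quad\text{eventually, for every small }\varepsilon. \tag{5}$$

By (5) and (G3), $\mathcal W_m^+$ is closed under sums, products and multiplication by $K[Y]$. It contains $E^w$ for $w>0$. By decreasing $\varepsilon$, we see that it is closed under $\partial/\partial Y_i$ and under linear substitutions in $Y$ with constant coefficients in $K$. Let $\mathcal W_m$ be the ring $\bigcup_wE^{-w}\mathcal W_m^+$.

**Lemma 4.1.** *Let $F\in\mathcal W_m$ be nonzero as a function.*

(a) *$F=E^w(P+F^+)$ for some $w\in\Gamma$, $0\ne P\in K[Y]$ and $F^+\in\mathcal W_m^+$.*

(b) *Suppose $P$ has total degree $d$ and its coefficient $k$ of $Y_m^d$ is nonzero. Then $F=E^wk(1+U)Q$, where $U\in\mathcal W_m^+$ and $Q\in\mathcal W_{m-1}[Y_m]$.*

*Proof.* (a) We may assume $F\in\mathcal W_m^+$. If its expansion vanishes, then $|F|\le\exp(-e^{\varepsilon\sigma})$ eventually. Fix $Y$, use the strip $|\operatorname{Im}s|\le\pi/\varepsilon$, and put $z=e^{\varepsilon s/2}$. We obtain a holomorphic function on a right half-plane which is $O(e^{-|z|^2})$. It vanishes by Phragmén–Lindelöf, contrary to the hypothesis.

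So there is a least weight $w_0$. Separate the finitely many terms of weight below a large $w_1$. By (4), the rest stays in $\mathcal W_m^+$ after division by $E^{w_0}$. The separated terms other than the first do so individually.

(b) Normalize $k=1$. By (G3), eventually $|P-Y_m^d|_\varepsilon\le\frac12\nu^{2d}$. A Neumann series shows that every $H$ has a unique decomposition $H=UP+R$ with $\deg_{Y_m}R<d$, and that
$$\nu^{2d}|U|_\varepsilon+|R|_\varepsilon\le2|H|_\varepsilon.$$
This division preserves $K[Y]$. So it acts on expansions, and it has norm at most $2$ for $\|\cdot\|_\varepsilon$.

The equation $P+F^+=(1+U)(P+R)$ reads $UP+R=F^+-UR$. Solve it by iteration, starting from zero. By (5), the iteration is eventually a uniform contraction. The least weight of the difference of successive iterates tends to infinity, so the expansions converge too. The limits $U,R$ lie in $\mathcal W_m^+$. Take $Q=P+R$. ∎

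**Proposition 4.2.** *Let $\phi,t_n,\tilde V$ be given by Lemma 3.5 for the scale $V'$. Let $\mathcal R\subset\mathcal W_m$ be countable, and let $y_n\in\mathbb R^m$ be bounded. After enlarging the slow scale $\tilde V$, there are bounded real germs $y(t)$ and $c>0$ such that $y(t_n)-y_n=O(e^{-ct_n})$ and*
$$F(\phi(t),y(t))\in G(\tilde V)\cup\{0\}\qquad\text{for all }F\in\mathcal R.$$

*Proof.* We use induction on $m$. For $m=0$, Lemma 4.1(a), (5) and Cauchy's estimates show that each nonzero $F$ lies in $G(V')$.

Let $m>0$. Choose real numbers $c_1,\dots,c_{m-1}$ algebraically independent over the countable field of finite limits of elements of $K$. Then $K(c_1,\dots,c_{m-1})$ is a $V$-field. Indeed, a nonzero polynomial in the $c_i$ becomes a unit after division by a coefficient of largest order.

Enlarge $K$ in this way, and substitute $Y_i+c_iY_m$ for $Y_i$ when $i<m$. Transform the $y_n$ accordingly. Now Lemma 4.1(b) applies to every nonzero $F\in\mathcal R$.

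Apply the induction hypothesis to the ring generated by $Y_1,\dots,Y_{m-1}$ and the coefficients of all the resulting $Q$. Its values along the resulting germs generate a countable $\tilde V$-field. Adjoin the last coordinate to this field by Lemma 3.4. Then every $Q(\phi,y)$ lies in $G(\tilde V)\cup\{0\}$.

By (G1), $y$ is bounded and $ty'\to0$. For bounded $Y$, the function $U$ and its first derivatives are exponentially small in $\sigma$. Since $t\phi'=O(\phi)$, it follows that $1+U(\phi,y)$ is a unit. Finally, $(E^wk)\circ\phi\in G(\tilde V)$. ∎

## 5. Proof of Theorem 5

**Coordinates.** Pass to a subsequence along which all rational linear forms in $T^n$, and their ratios, have limits in $[-\infty,\infty]$. Filter these forms by order of growth and choose an adapted basis. This gives coordinates $x=(x^0,\dots,x^l)$ and sequences
$$1\ll\Lambda_n^1\ll\dots\ll\Lambda_n^l,$$
where $\ll$ means that the ratio tends to zero. The block $x^0$ includes $a$ and converges along $p_n$. For $j\ge1$, every nonzero rational form in the block $x^j$ has size comparable to $\Lambda_n^j$.

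Insert a dummy variable, absent from the equations, as a new first block. Let it grow so slowly that
$$|x^0(p_n)-\lim x^0(p_n)|\le e^{-\Lambda_n^1}. \tag{6}$$
Choose $\delta_n\in(0,1)$ such that all points of $Z$ within $\delta_n$ of $p_n$ lie in the component of $p_n$. Choose $\Lambda_n^{l+1}\gg\Lambda_n^l+\log(1/\delta_n)$.

Let $I_j=\{i:T_i^n\asymp\Lambda_n^j\}$. Put $\mathcal F_l=\mathcal F$, and let $\mathcal F_{j-1}$ consist of the $I_j$-coefficients of the members of $\mathcal F_j$. Let $\mathcal R_j$ be the countable $\mathbb Q$-algebra generated by:

- the coordinates $x^{\le j}$;
- the exponentials of rational linear forms in $x^{\le j}$;
- the members of $\mathcal F_j$ and all their partial derivatives.

**Claim $(C_j)$, $0\le j\le l$.** *There are samples $s_n\asymp\Lambda_n^{j+1}$, a slow scale $V$, real germs $x(s)=x^{\le j}(s)$ and $c>0$ such that*
$$x(s_n)-x^{\le j}(p_n)=O(e^{-cs_n}),\qquad f(x(s))\in G(V)\cup\{0\}\quad\text{for all }f\in\mathcal R_j.$$

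These compositions make sense. By (G1) and (G3), $a(s)\to0$, and each $T_i(s)$ that occurs tends to infinity with argument tending to zero.

By (6), $(C_0)$ holds with a constant curve and $V=\mathbb Q\log s$.

**Inductive step.** Assume $(C_{j-1})$, so that $s_n\asymp\Lambda_n^j$. The values of $\mathcal R_{j-1}$ generate a countable $V$-field. Adjoin the coordinates $x^j$ one at a time by Lemma 3.4. Call the resulting field $K$ and the resulting curve $x(s)$. It still approximates $x^{\le j}(p_n)$ with error $O(e^{-cs_n})$, for some $c>0$.

For a rational form $\ell$ in $x^j$, put $w=\lim\ell(x(s))/s$. The map $\ell\mapsto w$ is injective, so it provides the data $\Gamma,\ell_w$ of §4. Choose $w_0\in\Gamma$ with $0<w_0<c$. Then
$$y_n=\big(x^{\le j}(p_n)-x(s_n)\big)/E^{w_0}(s_n)\longrightarrow0.$$
With $m$ the number of coordinates in $x^{\le j}$, we claim that
$$F(s,Y)=f(x(s)+E^{w_0}Y)\in\mathcal W_m\qquad\text{for all }f\in\mathcal R_j. \tag{7}$$

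For coordinates this is clear. An exponential becomes $kE^w\exp(E^{w_0}\ell(Y))$ with $k\in K$, and this lies in $\mathcal W_m$ by (5). Since $\mathcal W_m$ is closed under $\partial/\partial Y_i$, it remains to treat $f\in\mathcal F_j$.

Evaluate the arguments of $f$ at $x(s)+E^{w_0}Y$. For $i\in I_j$, the two components of $\xi(T_i)$ lie in $\mathcal W_m^+$. The remaining arguments have the form $z(s)+\eta$, where the components of $\eta$ lie in $\mathcal W_m^+$. Let $\zeta$ be the tuple of all these elements of $\mathcal W_m^+$.

Take $N_i=N$ for $i\in I_j$ and $N_i=\infty$ otherwise, and expand $f_{\mathbf N}$ about $(0,z(s))$. We may assume $\rho$ is small. By (2) and Cauchy's estimates,
$$\Big|F-\sum_{|\alpha|<N}c_\alpha(s)\zeta^\alpha\Big|\le C(|\zeta|/\rho_N)^N,\qquad |c_\alpha|\le C\rho_N^{-|\alpha|}, \tag{8}$$
whenever $|\zeta|\le\rho_N/2$. By Lemma 2.1(c), the $c_\alpha$ do not depend on $N$. They are values of elements of $\mathcal R_{j-1}$, so they lie in $K$. They are all holomorphic wherever $z(s)$ is in the domain. Give $F$ the expansion obtained formally from $\sum c_\alpha\zeta^\alpha$.

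Let $w_1$ be the least weight in $\zeta$. By (5), choose $\delta>0$ with $\|\zeta_i\|_\varepsilon\le e^{-2\delta\sigma}$ for all small $\varepsilon$. Take $\varepsilon$ small, with $\varepsilon<\delta$ and $\kappa\varepsilon<\delta$. At the point $s$, use
$$N=\lceil\nu\max(1,1/w_1)\rceil .$$
Eventually $\rho_N\ge e^{-\delta\sigma}$, so
$$\Big\|\sum_{0<|\alpha|<N}c_\alpha\zeta^\alpha\Big\|_\varepsilon=O(e^{-\delta\sigma}).$$
The remainder in (8) has no weights below $\nu$. Applying (8) on the doubled polydisc bounds its $\|\cdot\|_\varepsilon$-norm by $C\nu^\nu e^{-\delta\sigma N}$, which tends to zero. Thus $F-c_0\in\mathcal W_m^+$, and (7) follows.

Apply Lemma 3.5 with $\Lambda_n=\Lambda_n^{j+1}$. Then apply Proposition 4.2 to the functions (7). The curve
$$x(\phi(t))+E^{w_0}(\phi(t))\,y(t)$$
satisfies $(C_j)$.

**Conclusion.** Take the curve given by $(C_l)$. For $f\in\mathcal F$ we have $f(p_n)=0$, so Cauchy's estimates give $f(x(s_n))=O(e^{-cs_n})$. By (G3), the germ $f\circ x$ must be zero. By analyticity, all these functions vanish on any real ray on which $x$ is defined and stays in the domain. So the image of such a ray lies in $Z$. For large $n$ it passes within $\delta_n$ of $p_n$. All these $p_n$ lie in its component. ∎

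## 6. Necks

On the cylinder $[-2T,2T]\times S^1$, with coordinates $(\tau,\theta)$, put $\partial=\frac12(\partial_\tau-i\partial_\theta)$, $\bar\partial=\frac12(\partial_\tau+i\partial_\theta)$ and $r=e^{-T}$. Consider the conformally invariant system
$$\partial\bar\partial u=\mathcal N(u):=B(u)(\partial u,\bar\partial u). \tag{9}$$
Here $u$ takes values near $0\in\mathbb C^D$, the bilinear map $B(u)$ is holomorphic in $u$, and $\mathcal N(u)$ is real for real $u$.

Let $\mathcal A^j$ be the space of functions on $S^1$ whose Fourier coefficients satisfy $\sum(1+|k|)^j|f_k|<\infty$. Our data are $h=(h_0,h_1,h_-,h_+)$, where $h_0,h_1\in\mathbb C^D$ and $h_\pm\in\mathcal A^1$ have mean zero. Writing $u=\sum u_k(\tau)e^{ik\theta}$, define
$$\begin{aligned}Hh&=h_0+h_1r\tau+(\text{harmonic extension of }h_\pm),\\ \mathcal Pu&=u_0(0)+u_0'(0)\tau+(\text{harmonic extension of the nonzero modes of }u(\pm2T)).\end{aligned}$$

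For complex $T\in\Delta_\infty$, let $\tau$ run along the polygon with vertices $-2T,\ 1-2T,\ 0,\ 2T-1,\ 2T$. Put $d(\tau)=2\operatorname{Re}T-|\operatorname{Re}\tau|$ and
$$[u]_\gamma=\sum_k\sup_\tau e^{\gamma d(\tau)}|u_k(\tau)|,\qquad \|u\|_T=[u]_0+[\nabla u]_{1/4}+[\partial\bar\partial u]_{1/4}.$$

**Proposition 6.1.** *For $A$ large, $T\in\Delta_\infty$ and $h$ small, (9) has a unique small solution $u_{T,h}$ with $\mathcal Pu_{T,h}=Hh$. Smallness is measured in $\|\cdot\|_T$ and is uniform in $T$, and $\|u_{T,h}\|_T\le C\|h\|$. The traces*
$$u_{T,h}(\pm2T)\in\mathcal A^1,\qquad u_{T,h}(\pm(2T-1))\in\mathcal A^2$$
*are real GD maps of $(T,h)$.*

*Proof.* **Step 1: existence.** Let $\mathcal G$ invert $\partial\bar\partial$ subject to $\mathcal P\mathcal G=0$. On the mode $k\ne0$ it is given by the Dirichlet Green kernel. This kernel is $O(|k|^{-1}e^{-|k||\operatorname{Re}(\tau-\tau')|})$, and differentiation costs a factor $|k|$. On the zero mode, $\mathcal G$ integrates twice from $\tau=0$.

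Consequently $\|\mathcal Gg\|_T\le C[g]_{1/4}$ and $\|Hh\|_T\le C\|h\|$. On the $\epsilon$-ball of $\|\cdot\|_T$, the map $\mathcal N$ is $C\epsilon$-Lipschitz into $[\cdot]_{1/4}$. So
$$u=Hh+\mathcal G\mathcal N(u) \tag{10}$$
is solved by a uniform contraction.

The stated trace maps are bounded for $\|\cdot\|_T$. For the $\mathcal A^2$ traces, write $u=\mathcal Pu+\mathcal G\partial\bar\partial u$. The modes of the first term decay exponentially at these circles, and $\mathcal G$ gains two powers of $k$. Parametrize the polygon by a fixed interval. The Picard iterates, and hence the traces, are then holomorphic in $(T,h)$. They are real for real data.

**Step 2: a formal algebra.** Fix $N$ and put $L=N+1$. All constants below are independent of $N$. For $m,n\in\mathbb Z$ put
$$e_m=e^{m(\tau+i\theta)-2|m|T},\qquad \bar e_n=e^{n(\tau-i\theta)-2|n|T}.$$
Consider formal series in the monomials
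$$e_m\bar e_n\,r^a(\tau/2)^bT^c,\qquad a,b,c\ge0.$$
Multiplication uses $e_me_{m'}=r^{2(|m|+|m'|-|m+m'|)}e_{m+m'}$ and the same rule for $\bar e_n$.

For $i,j\in\{0,1\}$, define the *defect* of a monomial to be
$$a-b-c-i\,1_{m=0}-j\,1_{n=0}.$$
Let $\mathcal B^{ij}$ be the $\ell^1$ space on the monomials of nonnegative defect, with weights $L^{-\mathrm{defect}}$. Multiplication $\mathcal B^{ij}\times\mathcal B^{i'j'}\to\mathcal B^{i+i',j+j'}$ has norm at most one whenever the target is defined. Indeed, creating a zero index from nonzero indices produces at least a factor $r^4$.

Let $\mathcal X$ consist of the $v\in\mathcal B^{00}$ with
$$\partial v\in\mathcal B^{10},\qquad\bar\partial v\in\mathcal B^{01},\qquad\partial\bar\partial v\in\mathcal B^{11},$$
normed by the sum of the four norms. Then $\mathcal N:\mathcal X\to\mathcal B^{11}$ is $C\epsilon$-Lipschitz on the $\epsilon$-ball.

The operators $H$ and $\mathcal P$ make sense formally and are bounded into $\mathcal X$, for three reasons.

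- For $k>0$, the harmonic function equal to $e^{ik\theta}$ at the right end and $0$ at the left end is $(e_k-r^{4k}\bar e_{-k})/(1-r^{8k})$. Its norm is $O(k)$. The other cases are symmetric.
- Substituting $\tau=0$ or $\tau=\pm2T$ decreases neither $a$ nor $a-b-c$. Applied to $v$ and to $\partial_\theta v=i(\partial-\bar\partial)v$, this bounds $v_0(0)$ and the boundary data.
- The monomials of $(\partial+\bar\partial)v$ contributing to $v_0'(0)$ have $m=n$. If $m=0$, the definition of $\mathcal B^{10}$ and $\mathcal B^{01}$ leaves room for a factor $\tau$. If $m\ne0$, the substitution supplies $r^{4|m|}$. So $v_0'(0)\tau$ is bounded in $\mathcal X$.

**Step 3: a truncated solution.** Work modulo monomials with $a>N$. On the $(m,n)$ block, $\partial=m+\mathsf D$ and $\bar\partial=n+\mathsf D$, where $\mathsf D=\frac12\partial_\tau$ acts on $(\tau/2)^b$. Since $b\le N$, we have $\|\mathsf D\|\le\frac14$. So $I_m=(m+\mathsf D)^{-1}$ has norm at most $2/|m|$ for $m\ne0$.

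Put $I_0=2\int_0^\tau$. This raises $b$ by one, which the indicator terms in the defect allow. Define $\mathcal G_0=I_mI_n$ if $n\ne0$, and $\mathcal G_0=I_0I_m$ if $n=0$. Then $\mathcal G_0:\mathcal B^{11}\to\mathcal X$ is a uniformly bounded right inverse of $\partial\bar\partial$ on the truncated spaces. For example, when $m=0\ne n$, the function $v=I_0I_ng$ has $\partial v=I_ng$ and $\bar\partial v=nv+I_ng$.

A uniform contraction solves
$$v=Hh+(1-\mathcal P)\mathcal G_0\mathcal N(v)$$
in the truncated space, holomorphically in $h$, with $\|v\|_{\mathcal X}\le C\|h\|$. Regard $v$ as a series with $a\le N$. Then $\partial\bar\partial v-\mathcal N(v)\in\mathcal B^{11}$ and $\mathcal Pv-Hh\in\mathcal X$ are uniformly bounded and contain only monomials with $a>N$.

**Step 4: comparison.** Put $\rho_N=1/(8N^3)$, and suppose $|\xi(T)|<\rho_N$. For $A$ large,
$$L|\xi(T)|\le|\xi(T)|^{2/3}\le e^{-\operatorname{Re}T/2}\le e^{-d(\tau)/4}.$$
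A monomial divided by its weight has modulus at most
$$(L|\xi(T)|)^a\,e^{-(|m|+|n|)d(\tau)}.$$
In $\mathcal B^{10}$, $\mathcal B^{01}$ and $\mathcal B^{11}$, monomials with $m=n=0$ have $a\ge1$. Hence evaluation at $T$ is bounded from $\mathcal X$ to $\|\cdot\|_T$, and from $\mathcal B^{11}$ to $[\cdot]_{1/4}$. On terms with $a>N$ it gains a factor $(L|\xi(T)|)^N$.

Thus $v$ solves (10) up to an error of this size. The contraction gives
$$\|u_{T,h}-v\|_T\le C(|\xi(T)|/\rho_N)^N.$$

Finally, since $b+c\le a$, the traces of $v$ are power series in $\xi=(r,rT)$. They are uniformly bounded for $|\xi|<1/L$. At $\tau=\pm2T$ the bound holds in $\mathcal A^1$ by Step 2. At $\tau=\pm(2T-1)$ it holds in $\mathcal A^2$, because there $|e_m\bar e_n|\le e^{-|m|-|n|}$ and $|r\tau/2|\le1$. These traces are the approximants required by (2). ∎

## 7. Proofs of the geometric results

### The equation

Embed $M$ analytically in $\mathbb R^D$ (Morrey–Grauert), and let $\pi$ be the analytic nearest-point projection of a tubular neighborhood. The harmonic map equation has the form (9), with $B$ the Hessian of the embedding. Differentiating $u_\theta=J(u)u_\tau$ gives
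$$\Delta u=(D_{u_\theta}J)u_\tau-(D_{u_\tau}J)u_\theta,$$
which also has the form (9). Extend $B$, $J$ and the metric analytically to the neighborhood.

The members of our classes are exactly the solutions of (9) that satisfy the following *side conditions*: $\pi(u)=u$; the Cauchy–Riemann equation in case (J); and conformality in case (M). Solutions of (9) are real analytic, by Morrey's theorem. So on a connected surface it suffices to impose the side conditions on one open set.

### Compactness

We use the standard bubbling decomposition. See [IS] for (J), [SU, P] for (H), and [CT, Zhu] for (M). Given a sequence $(\Sigma_n,u_n)$ of bounded energy in one class, a subsequence has the following description.

1. There is a compact, possibly disconnected, Riemann surface $(X,j_0)$ with $k$ pairs of points and disjoint coordinate discs $x_i,y_i$ about them.
2. There are complex structures $j_b$ on $X$, depending analytically on a finite-dimensional real parameter $b$, which equal $j_0$ on these discs.
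3. $\Sigma_n$ is obtained from $(X,j_{b_n})$ by the plumbing $x_iy_i=t_i^n$, where $b_n\to0$ and $0\ne t_i^n\to0$.
4. The $u_n$ converge smoothly away from the chosen points. For every $\epsilon>0$ there is $\delta>0$ such that, for large $n$, $|\nabla u_n|\le\epsilon$ in the cylindrical metric on each neck $\{|x_i|,|y_i|\le e\delta\}$.

Here $X$ includes all bubbles and constant components. In cases (J) and (M), the family is the Deligne–Mumford family of the limit, stabilized by marked points, with Beltrami coefficients linear in $b$.

In case (H), $X$ consists of $\Sigma$ and the spheres of the bubble tree. We use Möbius coordinates on the spheres, and obtain $j_b$ from diffeomorphisms translating the coordinate discs. Every plumbed surface is then identified with $\Sigma$, smoothly in the parameters.

We may also assume $t_i^n>0$. Indeed, after passing to a subsequence and rotating coordinates, $\arg t_i^n\to0$. A small rotation can be absorbed into $j_b$ by a shear $(\tau,\theta)\mapsto(\tau,\theta+\vartheta\chi(\tau))$ on a fixed annulus. The resulting complex structure is analytic in $\vartheta$. We then shrink the discs.

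### Proof of Theorem 1

Suppose the $u_n$ have bounded energy and are pairwise inequivalent. Use the decomposition above with $\epsilon$ small. Write each neck $\{|x_i|,|y_i|\le\delta\}$ as $[-2T_i^n,2T_i^n]\times S^1$, so that $T_i^n\to\infty$.

**The necks are those of Proposition 6.1.** On each circle of a neck,
$$\int|u_\tau|^2\le C\int|u_\theta|^2 .$$
This is immediate in cases (J) and (M). In case (H) the circle bounds a disc, and the inequality follows from the Pohozaev identity.

Put $\gamma(\tau)=\int|u_\theta|^2$. Since $|\Delta u|\le C\epsilon|\nabla u|$, Wirtinger's inequality gives
$$\gamma''\ge\tfrac32\int|u_{\theta\theta}|^2-2\int|\Delta u|^2\ge(\tfrac32-C\epsilon^2)\gamma\ge\gamma.$$
The maximum principle and interior elliptic estimates now give
$$|\nabla^ju_n|\le C_j\,\epsilon\,e^{-d(\tau)/2}\qquad(j\ge1).$$

Pass to a subsequence, and on each neck take as origin the limit of the mean of $u_n$ at $\tau=0$. This is a point of $M$, and the constants of Proposition 6.1 are uniform over such points. Then $\|u_n\|_{T}\le C\epsilon$. The data $h^n$ of $u_n$ are also $O(\epsilon)$; for $h_1$ this uses $e^{-d(0)/2}=r$. Their boundary components are bounded in $C^3$, so a subsequence converges to some small $h^\infty$. By uniqueness, $u_n=u_{T^n,h^n}$ on the necks.

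**Matching.** Let $S$ be $X$ with the discs of radius $\delta/e$ removed. It overlaps the necks in the collars $2T_i-1\le|\tau|\le2T_i$. Let $\Theta$ be the union of the circles $|\tau|=2T_i$, which are fixed interior circles of $S$. Put $v_\infty=\lim u_n|_S$.

For $v\in W^{2,6}(S,\mathbb C^D)$ near $v_\infty$, let $\mathcal E_b(v)=0$ denote equation (9) for $j_b$. Define
$$\Phi(T,b,v,h)=\big(\mathcal E_b(v),\ (v-u_{T,h})|_{\partial S},\ (v-u_{T,h})|_\Theta\big),$$
with values in $L^6(S)\times W^{11/6,6}(\partial S)\times\mathcal A^1(\Theta)$.

We have $\mathcal A^2\subset C^2\subset W^{11/6,6}$ on circles. Also $W^{2,6}(S)\subset C^{1,2/3}(S)$, so Bernstein's theorem on absolutely convergent Fourier series shows that $v\mapsto v|_\Theta$ is compact into $\mathcal A^1$. By Proposition 6.1, $\Phi$ is a real GD map. Its limit $\Phi^0$ vanishes at $(0,v_\infty,h^\infty)$.

The derivative of $\Phi^0$ in $(v,h)$ is Fredholm. Indeed, the nonzero modes of $u_{T,h}|_\Theta$ are exactly $h_\pm$. So, modulo compact operators, the derivative is triangular. Its diagonal entries are an elliptic Dirichlet problem and the map $h\mapsto-h_\pm$.

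Apply Lyapunov–Schmidt reduction, using Lemma 2.1(b). The nearby zeros of $\Phi$ have the form $(v,h)=\Psi(T,a)$, where $\Psi$ is GD and $a$ consists of $b$ and finitely many kernel coordinates. They are cut out by finitely many real GD equations in $(T,a)$. Add the side conditions on $v$ at a countable dense set of points of $S$. These are also GD equations, on a common domain. Let $Z$ be the real zero set of the whole system.

At a point of $Z$, the difference $w=v-u_{T,h}$ vanishes on the boundary of each collar. It satisfies $|\Delta w|\le C\epsilon(|w|+|\nabla w|)$ there, so $w=0$ by Poincaré's inequality. The pieces therefore join to a solution of (9) on the plumbed surface, and the side conditions put it in our class. After identifying the necks with fixed cylinders, the solutions depend smoothly on the parameters. Thus piecewise $C^1$ paths in $Z$ give deformations.

For large $n$, the map $u_n$ corresponds to a point $(T^n,a^n)\in Z$, and $a^n\to0$. By Theorem 5, infinitely many of these points lie in one component. The corresponding maps are deformation equivalent, a contradiction. ∎

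### Proof of Theorem 2

A harmonic map is a critical point of the energy, so energy is constant along paths in (H). A weakly conformal harmonic map is also critical under variations of the complex structure. So energy is constant along paths in (M), where it equals area. Apply Theorem 1. ∎

### Proof of Theorem 3

A strictly nearly Kähler six-manifold is Einstein, so it is analytic in harmonic coordinates [DK]. The parallel $G_2$-form on its cone is then analytic, and hence so is $J$.

By (1) and Theorem 1, simple curves of area at most $E_0$ lie in finitely many deformation classes. Along a deformation,
$$\frac d{dt}\int u_t^*\omega=\int d\omega(\dot u_t,du_t\,\cdot,du_t\,\cdot)=0,$$
because a form of type $(3,0)+(0,3)$ vanishes when two arguments lie in one complex line. This is Verbitsky's computation [V]. So these curves have finitely many areas, all positive.

A cycle of area at most $E_0$ is therefore a sum of boundedly many simple curves, drawn from finitely many deformation classes. Deforming the summands gives a path of cycles of constant area. This path is continuous both as currents and in the Hausdorff distance. Both assertions follow. ∎

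### Proof of Corollary 4

The link of an associative integral cone without boundary is a closed integral 2-current in the nearly Kähler $S^6$, semicalibrated by $\omega$. Every such current is a pseudoholomorphic cycle, by the regularity theorem of De Lellis, Spadaro and Spolaor; see [DW, §§4–5]. The density of the cone is the area of its link divided by $4\pi$, so Theorem 3 applies. After a phase rotation, special Lagrangian cones in $\mathbb C^3$ are associative in $\mathbb R\oplus\mathbb C^3$. ∎

The proofs are not effective. They give no bound on the number of deformation classes, and they do not determine the individual values in these spectra.
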